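\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Remark}[Lemma]{Remark}

\title{Statistical stability for robust classes of\\
attractors with non-dominated hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study attractors of $C^2$ diffeomorphisms whose expanding and
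contracting directions need not be separated by a dominated splitting.
Under a tail condition on discs, we prove that finitely many SRB measures
describe almost every orbit, that they mix exponentially up to a period,
and that they are statistically stable with a H\"older modulus. The
condition holds on open sets of partially hyperbolic attractors with a
centre of any dimension and exponents of both signs.

The main application is to the five-dimensional H\'enon-like
diffeomorphisms introduced in \cite{V}, with a base of large degree. Every
nearby diffeomorphism has a unique SRB measure, which is exponentially
mixing and depends H\"older continuously on the map.
\end{abstract}

\section{Introduction}

A chaotic model is useful only if its predictions survive small errors in
the model. Individual orbits do not survive them, and outside the uniformly
hyperbolic setting the topological structure usually does not either. One
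may still hope that time averages do.

The {\em basin\/} of an invariant probability $\mu$ of a map $f$ is the set
of points $x$ such that
$$
\frac1n\sum_{j=0}^{n-1}\phi(f^jx)\longrightarrow\int\phi\,d\mu
\quad\text{for every continuous }\phi .
$$
We call $\mu$ an {\em SRB measure\/} if its basin has positive Lebesgue
measure. Following Alves and Viana \cite{AV}, $f$ is {\em statistically
stable\/} in a trapping region if, for $f$ and all nearby maps, one SRB
measure describes almost every orbit in the region, and this measure varies
continuously at $f$.

Viana \cite{V} constructed two open classes of non-uniformly hyperbolic
attractors. The first consists of cylinder maps, in which an expanding
circle map drives a quadratic map. Their SRB measures were found by Alves
\cite{A}, and their stability is the main application in \cite{AV}. For
partially hyperbolic diffeomorphisms, existence and stability are known when
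the centre is mostly contracting \cite{BV,D}, mostly expanding
\cite{ABV,AnV}, or a dominated sum of bundles of these two kinds \cite{MC}.
In all these results either nothing contracts, or a dominated splitting
keeps the expanding directions away from the contracting ones.

Viana's second class consists of diffeomorphisms, in which a solenoid
drives a H\'enon map. Here the fibre maps fold, an expanded vector may be
turned into a contracted one, and no splitting of the centre is available.
For a single H\'enon map this difficulty is handled by excluding parameters
\cite{BC}, and stability is known within the surviving set \cite{ACF}.
Viana showed that in his class two exponents are positive almost everywhere,
for every map. Obata \cite[Question 1.4]{O} recorded that even the existence
of SRB measures for these diffeomorphisms had not been addressed.

We develop here a theory of statistical stability that does not use a
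splitting between expansion and contraction, and we apply it to this second
class. An initial disc is decomposed into pieces which grow to a fixed size
at hyperbolic times. Only a small fraction of the mass is stopped at each
such time, and the centre of the new disc is averaged over. The resulting
renewal process then depends H\"older continuously on the disc and on the
map, and it has a quasi-compact transition operator. No Markov partition or
stable holonomy has to be constructed.

Several ingredients come from earlier work. Hyperbolic times are due to
Alves \cite{A}. The function $\varphi_n$ below is a variant of the effective
hyperbolicity of Climenhaga, Dolgopyat and Pesin \cite{CDP}, who used it to
prove existence of SRB measures. We also use the ideas of standard pairs
\cite{D}, towers \cite{Y}, renewal operators \cite{S} and spectral
perturbation \cite{KL}. The closest results we know are the following.
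Obata \cite{O} obtained unique SRB measures, by measure rigidity, for open
sets of skew products near the example of Berger and Carrasco \cite{BeC}; he
asked whether the skew product hypothesis can be removed. DeWitt and
Dolgopyat \cite{DD} proved exponential mixing for random area preserving
surface diffeomorphisms that expand on average. Ben Ovadia and Burguet
\cite{BB} gave general existence results for $C^\infty$ diffeomorphisms. To
our knowledge, none of these yields exponential mixing or statistical
stability on an open set of dissipative diffeomorphisms with a non-dominated
centre.

\subsection{Statement of results}

Let $U$ be a compact subset of a smooth Riemannian manifold $M$. All our
maps are $C^2$ diffeomorphisms from a fixed neighbourhood of $U$ onto their
image, with $f(U)\subset\inter U$. The case $U=M$ is allowed. Fix
$1\le q<\dim M$. For a $q$-plane $F\subset T_xM$ put
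$$
\chi_n^+(F)=\log\min_{v\in F,\,|v|=1}|Df^nv|,\qquad
\chi_n^-(F)=-\log\big\|Df^n\colon T_xM/F\to T_{f^nx}M/Df^nF\big\|,
$$
$$
\varphi_n=\min\{\chi_n^+,\ \chi_n^-,\ 2\chi_n^++\chi_n^-\}.
$$
The three terms control, in this order, the size of a disc tangent to $F$,
its distance to nearby discs, and its curvature. If $D$ is a submanifold,
$m_D$ is its volume, and $D_\rho$ is the set of points of $D$ whose closed
intrinsic ball of radius $\rho$ is compact. Curvature means the norm of the
second fundamental form.

We consider sets $\cU$ of maps satisfying two uniformity conditions.
\begin{itemize}
\item[(U1)] There are compact sets of $q$-planes $\cK_0\subset\inter\cK$,
with $\cK$ projecting onto $U$, such that $Df(\cK)\subset\cK_0$ for all
$f\in\cU$. The $C^2$ norm of $f$ and the norm of $Df^{-1}$ are bounded on
$\cU$.
\item[(U2)] There are $N\ge1$ and $c_0>0$ with the following property. Given
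$K,\rho>0$ there are $C,\gamma>0$ such that
$$
m_D\Big\{x\in D_\rho:\ \sum_{j=0}^{n-1}\varphi_N(Df^{jN}T_xD)<c_0n\Big\}
\le Ce^{-\gamma n}m_D(D)
$$
for all $f\in\cU$, $n\ge1$, and all $C^{1,1}$ submanifolds $D$ tangent to
$\cK$ with curvature at most $K$.
\end{itemize}
We compare probabilities by
$\dist(\mu,\nu)=\sup\{|\mu(\phi)-\nu(\phi)|:\|\phi\|_\Lip\le1\}$, where
$\|\phi\|_\Lip$ is the supremum norm plus the Lipschitz constant.

\begin{maintheorem}\label{t.A}
Let $\cU$ satisfy (U1) and (U2), and let $f\in\cU$.
\begin{enumerate}
\item There are finitely many SRB measures in $U$, and their basins cover
Lebesgue almost every point of $U$. Each is ergodic, has $q$ positive
exponents and all others negative, and has absolutely continuous conditional
measures on unstable manifolds.
\item Each of them has the form $\frac1k\sum_{j<k}f^j_*\nu$, where $\nu$ is
$f^k$-invariant and, for some $C,\tau>0$,
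$$
\big|\nu(\psi\cdot\phi\circ f^{kn})-\nu(\psi)\nu(\phi)\big|
\le Ce^{-\tau n}\|\psi\|_\Lip\|\phi\|_\Lip .
$$
\item There are $C,\vartheta>0$ such that every SRB measure of every
$f'\in\cU$ is within distance $C\,d_{C^1}(f,f')^\vartheta$ of a convex
combination of the SRB measures of $f$.
\item If $f$ has a unique SRB measure and it is mixing, then the same holds
for all maps in a $C^1$ neighbourhood of $f$ in $\cU$. On this neighbourhood
one may take $k=1$, and the constants in items 2 and 3 are uniform.
\end{enumerate}
\end{maintheorem}

Next we give conditions on a single map which imply (U1) and (U2) on a
neighbourhood. Fix $1\le u\le q$. A {\em flag\/} is a pair of subspaces
$E\subset F$ of some $T_xM$, of dimensions $u$ and $q$. Let $\hat f$ be the
map induced on flags, and $D^v\hat f$ its derivative along the fibres of the
flag bundle.
\begin{itemize}
\item[(P)] There is a compact set $\cF$ of flags, projecting onto $U$, with
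$\hat f(\cF)\subset\inter\cF$. There are $C>0$ and $\sigma<1$ such that, on
$\cF$,
$$
\max\{1,\|D^v\hat f^n\|\}\le C\sigma^n\min_{v\in E,\,|v|=1}|Df^nv|
\qquad(n\ge1).
$$
\end{itemize}
This expresses partial hyperbolicity with bunching. For an attractor with a
splitting $E^u\oplus E^c\oplus E^s$, one takes a neighbourhood of the flags
$E^u\subset F\subset E^u\oplus E^c$. Then (P) asks that the expansion of
$E^u$ exceed the non-conformality of $E^c$.

A {\em $K$-plaque\/} is a $u$-dimensional submanifold $P$ with a field of
flags $(T_xP,F_x)\in\cF$ which is $K$-Lipschitz for the intrinsic metric. A
{\em $(K,t)$-ball\/} is an intrinsic ball of radius $t$, centred in $P_t$, in
a $K$-plaque $P$.
\begin{itemize}
\item[(H)] There is $c_1>0$ such that, for every $K$, every small $t$, and
all $n\ge n(K,t)$, the averages of $\chi_n^+$ and of $\chi_n^-$ on every
$(K,t)$-ball are at least $c_1n$.
\end{itemize}
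For $q=u$ this is the mostly contracting condition. In general it says that
the centre mostly expands along $q-u$ dimensions and mostly contracts
transversally to them. No invariant bundles are attached to these two
behaviours.

\begin{maintheorem}\label{t.B}
If $f$ satisfies (P) and (H), then some $C^2$ neighbourhood of $f$ satisfies
(U1) and (U2).
\end{maintheorem}

We now describe Viana's diffeomorphisms. Let $a_0\in(1,2)$ be such that $0$
is strictly preperiodic for $Q(x)=a_0-x^2$, and $Q$ is topologically mixing
on $[Q^2(0),Q(0)]$. Fix an interval $I=[-x_*,x_*]\subset(-2,2)$ with
$Q(I)\subset\inter I$. Let $\mathbb D\subset\mathbb C$ be the closed unit
disc, $S^1=\RR/\mathbb Z$ and $U=S^1\times\mathbb D\times I\times[-1,1]$. Put
\begin{equation}\label{e.viana}
f_{\alpha,b,d}(\theta,w,x,y)=\Big(d\theta,\ \frac wd+\frac{e^{2\pi i\theta}}2,\
a_0+\alpha\sin2\pi\theta-x^2+by,\ -bx\Big).
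\end{equation}

\begin{maintheorem}\label{t.C}
Let $\alpha>0$ be small, $0<|b|<b_0(\alpha)$ and $d\ge d_0(\alpha,b)$. Every
$f$ in a $C^2$ neighbourhood of $f_{\alpha,b,d}$ has a unique SRB measure
$\mu_f$ in $U$. Its basin has full Lebesgue measure in $U$. It has two
positive and three negative exponents, absolutely continuous conditional
measures on unstable manifolds, and exponential decay of correlations for
Lipschitz observables. Moreover,
$$
\dist(\mu_f,\mu_{f'})\le C\,d_{C^1}(f,f')^\vartheta
$$
for all $f,f'$ in this neighbourhood.
\end{maintheorem}

The perturbations need not be skew products. The degree $d$ is chosen last,
and we have not compared our thresholds with those of \cite{V}. So
Theorem~\ref{t.C} concerns the large degree range of Viana's family, where
(P) holds.

\section{Hyperbolic times}\label{s.times}

In Sections \ref{s.times} to \ref{s.stability} we assume (U1) and (U2). We
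embed a neighbourhood of $U$ isometrically in a Euclidean space, and extend
each map by composing it with the nearest point retraction. Replacing $T_xM$
by the Euclidean space does not change $\chi_n^-$. From now on curvature
refers to the Euclidean space.

Write $g=f^N$, $\varphi=\varphi_N$ and $c=c_0/6$. The function $\varphi$ is
Lipschitz on $\cK$. We choose small constants $\e,\kappa,r$ and a large
integer $N_0$, in this order, uniformly for $f\in\cU$.

A {\em standard disc\/} $D$ with centre $x_D$ is a $C^{1,1}$ disc tangent to
$\cK$, of curvature at most $\e/r$, which is a graph over the closed ball of
radius $10r$ about $x_D$ in its tangent plane at $x_D$. These discs form a
compact metric space $\cX$, with the $C^1$ topology. Let $D(t)$ be the set of
points of $D$ within distance $t$ of $x_D$. Put
$$
k_D(z)=\max\{0,\,1-|z-x_D|/r\},\qquad D^\circ=\{z\in D:k_D(z)>0\},
$$
and let $\sigma_D$ be the probability proportional to $k_D\,m_D$.

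Let $d_n$ be the length metric of $g^nD$, pulled back to $D$, and let $J_n$
be the Jacobian of $g^n|D$. For $y\in D$ put
$$
\pi_n(y)=\min_{0\le i<n}\frac1{n-i}\sum_{l=i}^{n-1}\varphi(Dg^lT_yD).
$$

\begin{Lemma}\label{l.times}
Let $y\in D^\circ$, $n\ge N_0$ and $\pi_n(y)\ge2c$. The $d_n$-ball $V_n(y)$
of radius $20r$ about $y$ lies in $D(3r/2)$, and:
\begin{enumerate}
\item $g^nV_n(y)$ has curvature at most $e^{-c/2}\e/r$, and contains a unique
standard disc $D_{n,y}$ centred at $g^ny$;
\item on $V_n(y)$ we have $d_i\le e^{-c(n-i)}d_n$ for lengths of curves,
$|\pi_n-\pi_n(y)|\le c/4$, and $\chi^-_{nN}\ge7cn/4$;
\item $\log J_n$ is $(C\e/r)$-Lipschitz on $V_n(y)$ for $d_n$, where $C$ does
not depend on $\e$ or $r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\varphi^l=\varphi(Dg^lT_yD)$ and
$$
\rho_i=r\exp\Big(-\sum_{l=i}^{n-1}(\varphi^l-c)\Big)\le re^{-c(n-i)}.
$$
Let $W_i$ be the intrinsic ball of radius $20\rho_i$ about $g^iy$ in $g^iD$.
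We show by induction that $W_i$ avoids the boundary of $g^iD$ and has
curvature at most $\e/\rho_i$. For $i=0$ this holds if $N_0$ is large.

Suppose it holds for $i$, and take $r\le\e$. The tangent plane of $W_i$ moves
by at most $C\e$ in $\cK$. So $|\varphi-\varphi^i|\le c/4$ on $W_i$, if $\e$
is small. Therefore $g$ expands $W_i$ by at least $e^{\varphi^i-c/4}$, and
$W_{i+1}\subset gW_i$. The second fundamental form of the image, at $Dg\,v$,
is the normal part of $Dg\,\mathrm{II}(v,v)+D^2g(v,v)$. Its norm is at most
$$
e^{-2\chi_N^+-\chi_N^-}\frac{\e}{\rho_i}+C
\le e^{-3c/4}\frac\e{\rho_{i+1}}+C\le e^{-c/2}\frac\e{\rho_{i+1}},
$$
if $r$ is small. This completes the induction and proves item 1.

We have $g^iV_n(y)\subset W_i$, which gives item 2. More precisely, a curve of
$d_n$-length $L$ in $V_n(y)$ has $d_i$-length at most
$L(\rho_i/r)e^{-3c(n-i)/4}$. Along it, the tangent plane of $g^iD$ moves by
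at most $C\e(L/r)e^{-3c(n-i)/4}$. The logarithm of the Jacobian of $g$ is a
Lipschitz function on $\cK$, so summing over $i$ gives item 3.
\end{proof}

We now stop part of the mass at hyperbolic times. Let
$\zeta(t)=\max\{0,\min\{1,t\}\}$. Put $\Theta_n=0$ for $n<N_0$, and
$$
\Theta_n=\zeta(\pi_n/c-3)\,\zeta(e^{cn/4}k_D-1)\quad\text{for }n\ge N_0 .
$$
If $\Theta_n(y)>0$, we call $D_{n,y}$ a {\em child of order $n$} of $D$, and
write $\tau_{n,y}=g^{-n}_*\sigma_{D_{n,y}}$. Define measures on $D$ by
$\sigma_D^0=\sigma_D$ and
\begin{equation}\label{e.stop}
\sigma_D^n=\sigma_D^{n-1}-\kappa\int\Theta_n(y)\,\tau_{n,y}\,d\sigma_D^{n-1}(y).
\end{equation}

\begin{Lemma}\label{l.tail}
Each $\sigma_D^n$ is a positive measure, with a positive density on
$D^\circ$. There are $C,\gamma>0$, with $\gamma$ independent of $N_0$, such
that $\sigma_D^n(D)\le Ce^{-\gamma n}$ for all $D\in\cX$ and $n\ge0$.
\end{Lemma}

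\begin{proof}
Let $u_n$ be the density of $\sigma_D^n$, and $v_n=u_{n-1}/J_n$. Then
$u_n=(1-t_n)u_{n-1}$ on $D^\circ$, where
\begin{equation}\label{e.tn}
t_n(x)=\kappa\int\Theta_n(y)\,\frac{v_n(y)}{v_n(x)}\,
\frac{k_{D_{n,y}}(g^nx)}{Z(y)}\,J_n(y)\,dm_D(y).
\end{equation}
Here $k_{D_{n,y}}$ is extended by zero outside $D_{n,y}$, and its integral
$Z(y)$ is comparable to $r^q$. We prove by induction on $n\ge N_0$ that:
\begin{itemize}
\item[(a)] if $\pi_n(y)\ge2c$ and $k_D(y)\ge e^{-cn/4}$, then
$V_n(y)\subset D^\circ$ and $\log v_n$ is $(1/r)$-Lipschitz on $V_n(y)$ for
$d_n$;
\item[(b)] $0\le t_n\le C_1\kappa$, and $t_n$ is locally
$(C_1\kappa/r)$-Lipschitz for $d_n$.
\end{itemize}
The constant $C_1$ depends only on $q$, and we take $C_1\kappa\le1/2$.

Assume (b) for smaller indices. By Lemma~\ref{l.times}, $k_D$ is
$(e^{-cn}/r)$-Lipschitz on $V_n(y)$, so it is at least $e^{-cn/4}/2$ there.
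Since $\log u_{n-1}=\log u_0+\sum_{j<n}\log(1-t_j)$, the Lipschitz constant
of $\log v_n$ is at most
$$
\frac1r\Big(2e^{-3cn/4}+2C_1\kappa\sum_{j<n}e^{-c(n-j)}+C\e\Big)\le\frac1r .
$$
This proves (a). The points $y$ contributing to \eqref{e.tn} are within
$d_n$-distance $2r$ of $x$. They all lie in $V_n(y_0)$, for any one $y_0$
among them, so their images under $g^n$ have volume $O(r^q)$. By (a), the
ratio $v_n(y)/v_n(x)$ is bounded, and $O(1/r)$-Lipschitz in $x$. This proves
(b).

Suppose that $n\ge N_0$, $\pi_n(x)\ge5c$ and $k_D(x)\ge3e^{-cn/4}$. Then
$\Theta_n=1$ on $V_n(x)$, and \eqref{e.tn} gives $t_n(x)\ge\kappa/C$. Now let
the Birkhoff sum of $\varphi$ at $x$ up to time $n$ be at least $6cn$. By
Pliss' lemma \cite{Pl} there are at least $\theta_0n$ times $j\le n$ with
$\pi_j(x)\ge5c$, where $\theta_0>0$ depends only on $c$ and $\sup\varphi$. If
$n$ is large and $k_D(x)\ge3e^{-c\theta_0n/8}$, then $t_j(x)\ge\kappa/C$ at
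all those times that exceed $\theta_0n/2$. So $u_n(x)/u_0(x)$ is exponentially
small. The excluded points have exponentially small $\sigma_D$-measure, by
(U2) and the definition of $k_D$.
\end{proof}

\section{The renewal operator}\label{s.operator}

Two discs are compared by means of
$$
\Delta(D,D')=|x_D-x_{D'}|^2+\max\Big\{\sup_{z\in D(2r)}\dist(z,D'),\
\sup_{z\in D'(2r)}\dist(z,D)\Big\}.
$$
The square makes a displacement along the disc count much less than a
displacement across it. We do not need a triangle inequality, only that
$\Delta$ is continuous and vanishes on the diagonal of $\cX$.

In the next lemma primes refer to $f'$ and $D'$, and the norm of a measure is
its total variation.

\begin{Lemma}\label{l.compare}
There are $A,C_2>0$, independent of $N_0$, with the following property. Let
$f,f'\in\cU$, $D,D'\in\cX$ and
$$
\delta=\Delta(D,D')+d_{C^1}(f,f')\le e^{-A(n+1)}.
$$
There is an embedding $\Gamma\colon D(3r/2)\to D'$, independent of $n$ and
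moving points by at most $2\delta$, such that:
\begin{enumerate}
\item $\|\Gamma_*\sigma_D^n-\sigma'^{\,n}_{D'}\|$ and
$\sup|\Theta_n-\Theta_n'\circ\Gamma|$ are at most $e^{C_2(n+1)}\sqrt\delta$;
\item if $\Theta_n(y)$ and $\Theta_n'(\Gamma y)$ are positive, then
$\Delta(D_{n,y},D'_{n,\Gamma y})\le e^{C_2n}\delta$;
\item if in addition $f=f'$, then
$\Delta(D_{n,y},D'_{n,\Gamma y})\le e^{-cn}\delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Near $D(2r)$ both discs are graphs over the tangent plane of $D$ at $x_D$.
Let $\Gamma$ match the points having the same projection. The two graph
functions differ by at most $2\delta$ and have bounded second derivatives. By
interpolation, their first derivatives differ by $O(\sqrt\delta)$ on
$D(3r/2)$. The centres are within $\sqrt\delta$ of each other, so the image of
$\Gamma$ contains $D'(r)$.

Write $\delta_n$ for any bound of the form $e^{C(n+1)}\sqrt\delta$. It is
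small if $A$ is large. For $i\le n$ we have
$|g^iz-g'^i\Gamma z|\le e^{C(n+1)}\delta$. The derivatives of $g^i|D$ and of
$g'^i\circ\Gamma$ differ by at most $\delta_n$. Hence so do the tangent planes
of their images, the values of $\varphi$ on these planes, and the Jacobians.
Also $|k_D-k_{D'}\circ\Gamma|\le\delta_0$. This gives the estimate for
$\Theta_n$, and for $\sigma_D^0$.

Moreover, $\Gamma$ changes $d_n$-lengths by a factor between $1-\delta_n$ and
$1+\delta_n$. Suppose both cutoffs are positive at $y$. Then $\Gamma$ maps the
$d_n$-ball of radius $3r$ about $y$ into the $d_n'$-ball of radius $4r$ about
$\Gamma y$, and the same holds for $\Gamma^{-1}$. Item 2 follows. The density
of $\tau_{n,y}$ is $(k_{D_{n,y}}\circ g^n)J_n/Z(y)$, so we also get
$\|\Gamma_*\tau_{n,y}-\tau'_{n,\Gamma y}\|\le\delta_n$. By \eqref{e.stop},
$$
\|\Gamma_*\sigma_D^n-\sigma'^{\,n}_{D'}\|\le
2\|\Gamma_*\sigma_D^{n-1}-\sigma'^{\,n-1}_{D'}\|+\delta_n,
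$$
and item 1 follows by induction.

For item 3, let $g^nz\in D_{n,y}(2r)$ and $z'=\Gamma z$. Then
$$
g^nz=g^nz'+Dg^n(z')(z-z')+O(e^{Cn}\delta^2).
$$
By Lemma~\ref{l.times}, the component of the middle term normal to
$D'_{n,\Gamma y}$ has norm at most $2e^{-7cn/4}\delta$. The tangent component
is $O(e^{Cn}\delta)$, and the disc departs from its tangent plane
quadratically. So
$$
\dist(g^nz,D'_{n,\Gamma y})\le2e^{-7cn/4}\delta+e^{Cn}\delta^2 .
$$
The symmetric estimate is proved in the same way, and the squared distance
between the centres is at most $e^{Cn}\delta^2$. Item 3 follows when $A$ and
$N_0$ are large.
\end{proof}

For a function $h$ on $\cX$, let $|h|_0$ be its supremum norm and $|h|_\beta$
the least $L$ such that $|h(D)-h(D')|\le L\Delta(D,D')^\beta$. Define
$$
R_nh(D)=\kappa\int\Theta_n(y)\,h(D_{n,y})\,d\sigma_D^{n-1}(y).
$$
By Lemma~\ref{l.tail}, $\sum_nR_n1=1$ and $|R_nh|_0\le Ce^{-\gamma n}|h|_0$.
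Thus the $R_n$ define a Markov renewal process: a disc is replaced by a
random child, and time advances by the order of the child. Children depend
continuously on $(D,y)$, so $\sum R_n$ is a Feller operator.

Let $\beta>0$ be small in terms of $\gamma,A,C_2$. We claim that
\begin{equation}\label{e.Rn}
|R_nh|_\beta\le e^{-c\beta n}|h|_\beta+Ce^{-\gamma n/2}|h|_0 .
\end{equation}
Let $\delta=\Delta(D,D')$. If $\delta>e^{-A(n+1)}$, use the bound for
$|R_nh|_0$. Otherwise match the children by $\Gamma$. By item 3 of
Lemma~\ref{l.compare}, the matched mass contributes at most
$(e^{-cn}\delta)^\beta|h|_\beta$. The unmatched mass is at most
$C\min\{e^{C_2n}\sqrt\delta,e^{-\gamma n}\}\le Ce^{-\gamma n/2}\delta^\beta$.
This proves \eqref{e.Rn}.

Put $s=\min\{c\beta/2,\gamma/4\}$, and fix $N_0$ so large that
$\sum_{n\ge N_0}e^{(s-c\beta)n}\le1$. Let $\cB$ be the Banach space of
sequences $\Phi=(\Phi_j)_{j\ge0}$ of functions on $\cX$ for which the first of
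the norms
$$
\|\Phi\|=\sum_je^{sj}\big(|\Phi_j|_\beta+|\Phi_j|_0\big),\qquad
\|\Phi\|_w=\sum_j|\Phi_j|_0
$$
is finite. By the Arzel\`a--Ascoli theorem, its unit ball is compact for
$\|\cdot\|_w$. For $\Phi\in\cB$ and a Lipschitz function $\phi$ on $U$, define
$$
(\cP\Phi)_j=R_{j+1}\Phi_0+\Phi_{j+1},\qquad
(\iota\phi)_j(D)=\int\phi\circ g^j\,d\sigma_D^j .
$$
The argument that gave \eqref{e.Rn} shows that
$\|\iota\phi\|\le C\|\phi\|_\Lip$. By \eqref{e.stop},
\begin{equation}\label{e.semi}
\iota(\phi\circ g)=\cP\iota\phi .
\end{equation}
In particular $\mathbf 1=\iota1$ is fixed by $\cP$.

\begin{Proposition}\label{p.LY}
Uniformly on $\cU$,
$$
\|\cP^n\Phi\|_w\le C\|\Phi\|_w,\qquad
\|\cP^n\Phi\|\le e^{-sn}\|\Phi\|+C\|\Phi\|_w .
$$
For each $f\in\cU$ there are $p\ge1$, $\lambda<1$ and a projection $\Pi$ of
finite rank such that $\|\cP^{pn}-\Pi\|\le C\lambda^n$.
\end{Proposition}

\begin{proof}
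We have $(\cP^n\Phi)_0=\sum_{j\le n}U_{n-j}\Phi_j$, where $U_lh(D)$ is the
expected value of $h$ on the event that a renewal occurs at time $l$. So
$|(\cP^n\Phi)_0|_0\le\|\Phi\|_w$. Also
$$
(\cP^n\Phi)_j=\Phi_{j+n}+\sum_{i=1}^nR_{j+i}(\cP^{n-i}\Phi)_0 ,
$$
which gives the first inequality. By \eqref{e.Rn} and the choice of $N_0$,
$\|\cP\Phi\|\le e^{-s}\|\Phi\|+C|\Phi_0|_0$. Iterating gives the second.

By the theorem of Ionescu Tulcea and Marinescu \cite{IM}, the spectrum of
$\cP$ on the unit circle consists of finitely many semisimple eigenvalues of
finite multiplicity, and the rest lies in a smaller disc. It remains to see
that these eigenvalues $\omega$ are roots of unity.

The eigenvectors for $\omega$ correspond, through $h=\Phi_0$ and
$\Phi_j=\sum_{n>j}\omega^{j-n}R_nh$, to the solutions of
$h=\sum_n\omega^{-n}R_nh$ with $|h|_\beta<\infty$. Let $Z$ be the closed set
where $|h|$ is maximal. Equality in the triangle inequality, and continuity,
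show that
\begin{equation}\label{e.rigid}
D'\in Z\ \text{ and }\ h(D')=\omega^nh(D)
\quad\text{if $D'$ is a child of order $n$ of $D\in Z$.}
\end{equation}
So the process may be restricted to $Z$, with the same estimates. The powers
of $h|Z$ show that every power of $\omega$ is an eigenvalue of the restricted
operator. Hence $\omega$ has only finitely many powers.
\end{proof}

\section{SRB measures}\label{s.srb}

We prove items 1 and 2 of Theorem~\ref{t.A}. Put $G=g^p$. By \eqref{e.semi},
$G^n_*g^j_*\sigma_D^j$ converges to the $G$-invariant measure
$\phi\mapsto(\Pi\iota\phi)_j(D)$. These limits span a finite dimensional
space $\mathcal M$. Denote by $\mu_D$ the limit for $j=0$. It depends
continuously on $D$.

Run the renewal process $(T_k,D_k)$ from $T_0=0$ and $D_0=D$. The preimages
under $g^{T_k}$ of the supports of $\sigma_{D_k}$ are nested, and shrink to a
random point $x$. By \eqref{e.stop}, $x$ has law $\sigma_D$. Let $\cA_n$ be
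the $\sigma$-algebra generated by the renewals up to time $pn$. If the last of
these is $(pn-j,D')$, then the conditional law of $G^nx$ is
$g^j_*\sigma_{D'}^j/\mathbf 1_j(D')$. For Lipschitz $\phi$, set
$$
W_n=\lim_{l\to\infty}\EE[\phi(G^lx)\mid\cA_n]
=\frac{(\Pi\iota\phi)_j(D')}{\mathbf 1_j(D')},\qquad \xi_n=\phi(G^nx)-W_n .
$$
The sequence $W_n$ is a bounded martingale.

\begin{Lemma}\label{l.cov}
There are $C,\tau>0$ such that, for all $n,l\ge0$,
$$
\big|\EE[\psi(G^nx)\,\xi_{n+l}]\big|\le Ce^{-\tau l}\|\psi\|_\Lip\|\phi\|_\Lip,
\qquad \big|\EE[\xi_n\xi_{n+l}]\big|\le Ce^{-\tau l}\|\phi\|_\Lip^2 .
$$
\end{Lemma}

\begin{proof}
Given a renewal $(pn-j,D')$, the probability of no further renewal up to time
$pn$ is $\mathbf 1_j(D')$. Summing over $j$,
$$
\EE\big|\EE[\xi_{n+l}\mid\cA_n]\big|\le\|(\cP^{pl}-\Pi)\iota\phi\|_w
\le C\lambda^l\|\phi\|_\Lip .
$$
By Lemma~\ref{l.tail}, there is a renewal between the times $p(n+l/2)$ and
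$p(n+l)$, except on an event of probability $O(e^{-\gamma l/2})$. In that
case item 2 of Lemma~\ref{l.times} shows that $\cA_{n+l}$ determines $G^nx$
up to an error $O(e^{-cl/2})$. So $\psi(G^nx)$ is exponentially close in
$L^1$ to a bounded $\cA_{n+l}$-measurable variable. Conditioning at the
midpoint between $n$ and $n+l$ gives both inequalities.
\end{proof}

\begin{Proposition}\label{p.basins}
There are finitely many ergodic $G$-invariant probabilities $\nu_i$ whose
basins $B_i$ under $G$ cover $\sigma_D$-almost every point, for every
$D\in\cX$. The functions $w_i(D)=\sigma_D(B_i)$ are continuous, and
$\mu_D=\sum_iw_i(D)\nu_i$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{l.cov}, the average of any $l$ consecutive $\xi_n$ has second
moment $O(1/l)$. The Borel--Cantelli lemma along the squares gives
$\frac1l\sum_{n<l}\xi_n\to0$ almost surely. So the time average of $\phi$
equals $W_\infty=\lim W_n$. Taking a countable dense set of functions $\phi$,
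we find that $x$ is almost surely in the basin of a probability $\mu_x$. It
is a limit of elements of $\mathcal M$, hence belongs to $\mathcal M$.

Let $\phi_l=\frac1l\sum_{n<l}\phi\circ G^n$. Then
$$
\EE\int|\phi_l-\mu_x(\phi)|^2\,d\mu_x
=\lim_{n\to\infty}\frac1n\sum_{i<n}\EE|\phi_l(G^ix)-W_\infty|^2\le\frac Cl .
$$
Letting $l\to\infty$ shows that $\mu_x$ is almost surely ergodic. Distinct
ergodic measures are linearly independent, so $\mathcal M$ contains only
finitely many. The formula for $\mu_D$ follows by dominated convergence, and
it implies that the $w_i$ are continuous.
\end{proof}

We discard those $\nu_i$ for which $w_i$ vanishes identically. If $r$ is
small, (U1) allows us to cover $f(U)$ by finitely many smoothly foliated boxes
whose leaves are covered by the sets $D^\circ$ of standard discs. By Fubini's
theorem, the basins $B_i$ cover Lebesgue almost all of $U$.

Fix $i$, and start the process at a disc with $w_i(D)>0$. On the event
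$x\in B_i$, L\'evy's zero--one law shows that the $\sigma_{D_k}$-measure of
the basin of $g^{T_k}_*\nu_i$ tends to $1$. By compactness and continuity,
\begin{equation}\label{e.pure}
\mu_D=g^l_*\nu_i\quad\text{for some }D\in\cX\text{ and }l\ge0 .
\end{equation}
Every child $D'$ of this disc has the same property, with another $l$. A
child is tangent to $\cK_0$, extends beyond radius $10r$, and satisfies the
curvature bound strictly. So we may move it transversally through a family of
standard discs filling an open set. By continuity, the basin of $\mu_{D'}$
has positive measure on all these discs, hence positive Lebesgue measure.

Thus the $\nu_i$ are exactly the SRB measures of $G$. The map $f_*$ permutes
them, and their averages along the cycles are the SRB measures of $f$. These
averages are ergodic.

Start the process at a disc as in \eqref{e.pure}, and write $\nu=\mu_D$. Then
$W_n=\nu(\phi)$ almost surely. Letting $n\to\infty$ in the first inequality of
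Lemma~\ref{l.cov} gives
$$
|\nu(\psi\cdot\phi\circ G^l)-\nu(\psi)\nu(\phi)|
\le Ce^{-\tau l}\|\psi\|_\Lip\|\phi\|_\Lip .
$$
This proves item 2.

It remains to describe the measures along unstable manifolds. To a stationary
probability $\pi$ of $\sum R_n$ we associate
\begin{equation}\label{e.Lambda}
\Lambda_\pi(\Phi)=\frac{\sum_j\int\Phi_j\,d\pi}{\sum_j\int\mathbf 1_j\,d\pi},
\qquad \mu^\pi(\phi)=\Lambda_\pi(\iota\phi).
\end{equation}
The functional $\Lambda_\pi$ is positive and $\cP$-invariant, and
$|\Lambda_\pi(\Phi)|\le\|\Phi\|_w$. So $\mu^\pi$ is a $g$-invariant
probability. Let $\bar\nu$ be an SRB measure of $g$. The discs $D$ for which
$\sigma_D$ gives full measure to the basin of $\bar\nu$ form a closed set. It
is non-empty by \eqref{e.pure}, and it contains the children of its elements.
So it carries a stationary $\pi$. Then $\mu^\pi$ gives full measure to the
basin of $\bar\nu$, which forces $\mu^\pi=\bar\nu$.

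By (U2) and the Borel--Cantelli lemma, $\chi_n^+$ and $\chi_n^-$ grow at least
linearly at almost every point of a standard disc. They bound from below,
respectively, the logarithm of the $q$-th singular value of $Df^n$ and minus
the logarithm of the next one. So $\bar\nu$ has $q$ positive exponents and all
the others are negative. By stationarity, $\pi$-almost every disc has an
infinite chain of ancestors. Its backward iterates then shrink exponentially,
by Lemma~\ref{l.times}. Hence $D^\circ$ is an open piece of a Pesin unstable
manifold. Formula \eqref{e.Lambda} presents $\bar\nu$ as an integral of
absolutely continuous measures on such pieces. This completes the proof of
item 1.

\section{Statistical stability}\label{s.stability}

Let $f,f'\in\cU$ and $\delta=d_{C^1}(f,f')$. Apply Lemma~\ref{l.compare} with
$D=D'$ for $n$ up to a small multiple of $\log(1/\delta)$, and
Lemma~\ref{l.tail} for larger $n$. We obtain $\beta'>0$ such that
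\begin{equation}\label{e.close}
\|(\cP'-\cP)\Phi\|_w\le C\delta^{\beta'}\|\Phi\|,\qquad
\|\iota'\phi-\iota\phi\|_w\le C\delta^{\beta'}\|\phi\|_\Lip .
\end{equation}

\begin{proof}[Proof of item 3 of Theorem~\ref{t.A}]
An SRB measure $\mu'$ of $f'$ is an average of SRB measures of $g'$. So
$\mu'=\Lambda'\circ\iota'$, where $\Lambda'$ is an average of functionals as in
\eqref{e.Lambda}. Let $p$ and $G$ refer to $f$, and let $\|\phi\|_\Lip\le1$.
By invariance of $\mu'$ and \eqref{e.close},
\begin{align*}
\mu'(\phi)=\mu'(\phi\circ g'^{\,pn})
&=\Lambda'\big(\iota(\phi\circ G^n)\big)+O(e^{Cn}\delta^{\beta'})\\
&=\Lambda'(\Pi\iota\phi)+O(\lambda^n+e^{Cn}\delta^{\beta'}).
\end{align*}
Taking for $n$ a small multiple of $\log(1/\delta)$ makes the error
$O(\delta^\vartheta)$. The functional $\phi\mapsto\Lambda'(\Pi\iota\phi)$ is a
non-negative combination of the $\nu_i$, of total mass
$1+O(\delta^\vartheta)$. Finally, replace $\phi$ by the average of
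$\phi\circ f^j$ over $0\le j<Np$. This changes $\mu'(\phi)$ by $O(\delta)$,
and it replaces each $\nu_i$ by an SRB measure of $f$.
\end{proof}

For item 4 we must know that the renewal process has no periodicity, and no
decomposition, beyond those of the map itself.

\begin{Lemma}\label{l.simple}
If $f$ has a unique SRB measure $\mu$ and it is mixing, then $1$ is a simple
eigenvalue of $\cP$, and there is no other on the unit circle.
\end{Lemma}

\begin{proof}
Since $\mu$ is ergodic for $G$, it is the only $\nu_i$. So $\mu^\pi=\mu$ for
every stationary $\pi$. Let $h$ and $\omega$ be as in the proof of
Proposition~\ref{p.LY}, and let $Z$ be any closed set satisfying
\eqref{e.rigid}.

Suppose that $D,D'\in Z$, that $j\ge j'$, and that $g^jD^\circ$ and
$g^{j'}D'^\circ$ have a relatively open set in common. We claim that
$\omega^jh(D)=\omega^{j'}h(D')$. Take an open set $O\subset D^\circ$ with
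$g^{j-j'}O\subset D'^\circ$. By (U2) and Pliss' lemma, some $y\in O$ satisfies
$\pi_n(y)\ge5c$ for arbitrarily large $n$. The same inequality holds for
$g^{j-j'}y\in D'$ at time $n-j+j'$. When $n$ is large we have
$V_n(y)\subset O$, and $D_{n,y}$ is a child of both discs, of orders $n$ and
$n-j+j'$. The claim follows from \eqref{e.rigid}.

Consider the discs $D\in Z$ for which $D^\circ$ is an open piece of an
unstable manifold. Two iterates of such pieces that meet have an open set in
common. So the formula $\tilde h=\omega^jh(D)$ on $g^jD^\circ$ defines a
function, and $\tilde h\circ g=\omega\tilde h$. Its graph is an analytic set,
so it is $\mu$-measurable. It is defined $\mu$-almost everywhere, because $Z$
carries a stationary measure.

Take for $Z$ the set where $|h|$ is maximal. Then $\tilde h$ is a non-zero
eigenfunction of the mixing system $(g,\mu)$, so $\omega=1$. Now we may assume
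that $h$ is real. The sets where $h$ is maximal and minimal both satisfy
\eqref{e.rigid}; let $Z$ be their union. Each of the two carries a stationary
measure. So $\tilde h=\max h$ almost everywhere and $\tilde h=\min h$ almost
everywhere. Hence $h$ is constant.
\end{proof}

\begin{proof}[Proof of item 4 of Theorem~\ref{t.A}]
By Lemma~\ref{l.simple}, $\|\cP^n\Phi-\Lambda(\Phi)\mathbf 1\|\le
C\lambda^n\|\Phi\|$ for a bounded functional $\Lambda$. Put
$\Psi=\cP'^n\Phi-\Lambda(\Phi)\mathbf 1'$. By \eqref{e.close} and
Proposition~\ref{p.LY},
$$
\|\Psi\|\le C\|\Phi\|,\qquad
\|\Psi\|_w\le C(\lambda^n+n\delta^{\beta'})\|\Phi\| .
$$
Choose $n$ large and then $\delta$ small. Another application of
Proposition~\ref{p.LY} gives $\|\cP'^n\Psi\|\le\|\Phi\|/2$. So $\cP'^{2n}$ has
norm at most $1/2$ on the quotient of $\cB$ by $\mathbf 1'$.

It follows that $\cP'^l\Phi$ converges to a multiple of $\mathbf 1'$, at an
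exponential rate which is uniform for $f'$ near $f$. Thus $p=1$ for $f'$, and
$\mu_D$ does not depend on $D$. So there is one SRB measure for $g'$, and it
is $f'$-invariant. The proofs of items 2 and 3 now have uniform constants.
Applying item 2 to $\phi\circ f'^j$, $0\le j<N$, gives the estimate with
$k=1$.
\end{proof}

\section{Uniformity conditions}\label{s.uniform}

We prove Theorem~\ref{t.B}. Let $\cK$ be the set of the planes $F$ occurring
in $\cF$. Condition (U1) holds on a neighbourhood of $f$, because the
projection from flags to planes is open.

By (P), some iterate of $f$ expands plaques by a factor at least $2$, and
sends $K$-plaques to $(K/2+C)$-plaques. So there is $K_*$ such that $f^n$
sends $K$-plaques to $K_*$-plaques for all $n\ge n_0(K)$. Consider Lipschitz
constants with respect to the metric of the image plaque. Summing a geometric
series, the logarithm of the Jacobian of $f^n$ has Lipschitz constant at most
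$C$, and a Birkhoff sum of a Lipschitz function $\psi$ on $\cF$ has Lipschitz
constant at most $C\,\Lip(\psi)$. After increasing $n_0(K)$, the constant $C$
does not depend on $K$. All this is uniform on a $C^2$ neighbourhood of $f$.

Let $P$ be a $K_*$-plaque, $t$ be small, $Y\subset P_{2t}$, and $Y^t$ be the
$t$-neighbourhood of $Y$. Suppose that $\log w$ is $L$-Lipschitz, and that
$\psi\ge0$ has average at most $a$ on every ball of radius $t$ centred in
$Y^t$. Then
\begin{equation}\label{e.fubini}
\int_Yw\psi\,dm_P\le e^{(C+L)t}\,a\int_{Y^t}w\,dm_P .
\end{equation}
Indeed, all these balls have the same volume up to a factor $1+O(t)$, and we
may integrate over their centres and use Fubini's theorem.

\begin{Lemma}\label{l.LD}
There is $C_0>0$ with the following property. Let $N\ge n_0(K_*)$, let $\psi$
be Lipschitz on $\cF$, and write $S_n\psi=\sum_{j<n}\psi\circ\hat f^{jN}$.
Suppose that, for some small $t$ and some $\tau>0$, the average of $\psi$ on
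every $(K_*,t)$-ball is at least $C_0t|\psi|_0+2\tau$. Then there are
$c',\gamma>0$ such that, for all $K,\rho$ and every $K$-plaque $P$,
$$
m_P\{x\in P_\rho:S_n\psi(x)<c'n\}\le C(K,\rho)\,e^{-\gamma n}m_P(P).
$$
The constants depend on $\psi$ only through $t$, $\tau$ and bounds for its
Lipschitz norm, and they are uniform near $f$.
\end{Lemma}

\begin{proof}
Let $B$ be a $(K_*,t')$-ball, for any small $t'$. Apply \eqref{e.fubini} on
$f^{jN}B$ to the function $|\psi|_0-\psi$, with $w$ the density of the image
of normalized volume. The boundary layer that must be removed has measure
tending to zero as $j\to\infty$. So, for a suitable $C_0$, the average of
$\psi\circ\hat f^{jN}$ on $B$ is at least $2\tau-o(1)$. Hence there is
$n_1=n_1(t')$ such that $S_{n_1}\psi$ has average at least $\tau n_1$ on every
$(K_*,t')$-ball.

Put $\eta=\tau/(2|\psi|_0^2n_1)$. Since $e^{-y}\le1-y+y^2$ for $|y|\le1$, the
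average of $e^{-\eta S_{n_1}\psi}$ on these balls is at most
$$
a=1-\tau^2/(4|\psi|_0^2).
$$
On $f^{jn_1N}P$, let $w_j$ be the density of the image of the measure
$e^{-\eta S_{jn_1}\psi}m_P$. For large $j$, the function $\log w_j$ has a
Lipschitz constant $L$ that does not depend on $n_1$, because
$\eta\le\tau/|\psi|_0^2$. So we may choose $t'$ at the outset so that
$a'=e^{(C+L)t'}a<1$.

Choose numbers $\rho^{(j)}$ increasing to $\rho$, with increments
$C2^{-j/C}$ for large $j$. If $C$ is large and $j\ge j_0(K,\rho)$, these
increments exceed the size of the preimage of a $2t'$-ball. Then
\eqref{e.fubini} gives
$$
\int_{P_{\rho^{(j+1)}}}e^{-\eta S_{(j+1)n_1}\psi}\,dm_P\le
a'\int_{P_{\rho^{(j)}}}e^{-\eta S_{jn_1}\psi}\,dm_P .
$$
So the integral of $e^{-\eta S_n\psi}$ over $P_\rho$ decays exponentially.
Markov's inequality concludes the proof.
\end{proof}

We apply the lemma twice. There is $B_0$ with $|\chi_n^\pm|\le B_0n$. Choose
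$t$ with $C_0B_0t<c_1/2$. By (H), the lemma applies to $\psi=\chi_N^+$ and to
$\psi=\chi_N^-$, for a large $N$. The sequences $\chi_n^\pm$ are
superadditive. So there is $c_2>0$ such that both exceed $c_2n$ on $P_\rho$,
outside a set of exponentially small measure. Where they do, we also have
$\varphi_n\ge c_2n$.

Now choose $t$ with $3C_0B_0t<c_2/4$. For a new, large $N$, the average of
$\varphi_N$ on every $(K_*,t)$-ball exceeds $c_2N/2$, while
$|\varphi_N|\le3B_0N$. These inequalities remain true near $f$. So
Lemma~\ref{l.LD} applies to $\varphi_N$, uniformly on a $C^2$ neighbourhood.

Finally, let $D$ be as in (U2), and $z\in D_\rho$. Choose $E$ with
$(E,T_zD)\in\cF$. Write $D$ near $z$ as a graph over $T_zD$, and foliate it by
the parts lying over the affine subspaces parallel to $E$. On a neighbourhood
of $z$ whose size depends only on $K$ and $\rho$, the images of the leaves
under $f^N$, with the tangent planes of $f^ND$, are $K'$-plaques with
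$K'=K'(K)$. We cover $D_\rho$ by such neighbourhoods, with bounded overlap.
Lemma~\ref{l.LD} and Fubini's theorem give (U2). This proves
Theorem~\ref{t.B}.

\section{Expansion on average}\label{s.average}

Let $H_\theta$, $\theta\in S^1$, be a smooth family of embeddings of a compact
region $\Sigma$ of the plane, or of the flat torus, into its interior. Assume
$|\det DH_\theta|\le1$. Write $H^n=H_{\theta_{n-1}}\circ\cdots\circ
H_{\theta_0}$, and let $\EE$ refer to independent uniform $\theta_j$.

\begin{Proposition}\label{p.skew}
Suppose that, for some $n_1$,
\begin{equation}\label{e.average}
\EE\log|DH^{n_1}(z)v|>0\quad\text{for all $z\in\Sigma$ and all unit vectors $v$.}
\end{equation}
Then, for all large $d$, the map
$$
f(\theta,w,z)=\big(d\theta,\ w/d+e^{2\pi i\theta}/2,\ H_\theta(z)\big)
$$
of $S^1\times\mathbb D\times\Sigma$ satisfies (P) and (H), with $u=1$ and
$q=2$.
\end{Proposition}

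\begin{proof}
The map is an embedding for $d\ge3$, since $\sin(\pi/d)>2/d$. Let $\cF$ consist
of the flags $(E,E\oplus V)$ such that $E$ is spanned by $(1,\dot w,\dot z)$
with $|\dot w|,|\dot z|\le1$, and $V$ is spanned by $(0,w_v,v)$ with
$|w_v|\le|v|=1$. For large $d$ this set is mapped into its interior. The line
$E$ is expanded at rate $d$. In the coordinates $(E,V)$, the norm of
$D^v\hat f$ is bounded independently of $d$. This gives (P).

The angle between $E$ and $V$ is bounded below, so
$\chi_n^+\ge\log|DH^nv|-C$ when $d\ge\sup\|DH\|$. The quotient by $F$ is
uniformly isomorphic to $(\mathbb C\times\RR^2)/V$. Splitting $\RR^2$ into the
line of $v$ and its orthogonal complement, we see that the norm of $Df^n$ on
this quotient is at most
$$
C\Big(d^{-n}+d^{-n}\frac{\|DH^n\|}{|DH^nv|}+\frac{|\det DH^n|}{|DH^nv|}\Big)
\le\frac C{|DH^nv|}.
$$
Thus $\chi_n^-\ge\log|DH^nv|-C$ as well.

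Plaques are graphs over $\theta$. Under one iterate, the Lipschitz constant
$L$ of $\theta\mapsto(z,\pm v)$ becomes at most $(C'L+C')/d$, with $C'$
independent of $d$. So it is eventually at most $2C'/d$. Call a graph over
$[0,1]$ with this bound {\em flat}. For large $d$, a flat graph is mapped to
$d$ flat graphs.

As $d\to\infty$, the vector $(\theta,d\theta,\dots,d^{n_1-1}\theta)$ becomes
equidistributed. By \eqref{e.average} and compactness, there is $c'>0$ such
that $\int_0^1\log|DH^{n_1}v|\,d\theta\ge c'$ on every flat graph, for all
large $d$. Hence $\int_0^1\log|DH^nv|\,d\theta\ge c'n/n_1-C$ on every flat
graph. A high iterate of a $(K,t)$-ball is a union of flat graphs and two end
pieces. The end pieces carry little mass, and on each flat graph the image of
arc length is almost proportional to $d\theta$. This gives (H).
\end{proof}

We now check \eqref{e.average} for the family in \eqref{e.viana}, starting
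with $b=0$. Let $t_j=a_0+\alpha\sin2\pi\theta_j$ and $x_{j+1}=t_j-x_j^2$. For
every Borel set $Y\subset\RR$ of length $|Y|$,
\begin{equation}\label{e.arcsine}
\PP(t_j\in Y)\le C\sqrt{|Y|/\alpha}.
\end{equation}

\begin{Lemma}\label{l.one}
There is $c_3>0$ such that, for small $\alpha$, all $x_0\in I$ and all $n$,
$$
\EE\sum_{j=1}^n\log|2x_j|\ge c_3n-C(\alpha).
$$
\end{Lemma}

\begin{proof}
In this proof $C$ and $c'$ are positive constants independent of $\alpha$.

\smallskip
\noindent{\em Step 1: an almost expanding metric.}
Let $P_Q$ be the postcritical set of $Q$. It is finite, avoids $0$, and ends
in a repelling cycle. The map $Q$ is uniformly expanding on its Julia set,
which contains $I$, for its orbifold metric $\varrho(x)|dx|$; see
\cite[\S19]{M}. This metric has singularities of type $|x-x'|^{-1/2}$ at the
points $x'\in P_Q$. So $W=\varrho^{-2}$ is Lipschitz on $I$ and vanishes
exactly on $P_Q$, and for some $\lambda_0>1$
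$$
W(Qx)\le\lambda_0^{-2}(2x)^2W(x).
$$
Since the cycle is repelling, after reducing $\lambda_0$ there is a positive
Lipschitz function $W_1$ satisfying the same inequality on a neighbourhood
$\mathcal N$ of $P_Q$ that stays away from $0$.

Put $W_\alpha=W+L\alpha W_1$, with $L$ a large constant, and fix
$1<\lambda_1<\lambda_0$. We have
$W_\alpha(x_{j+1})\le W_\alpha(Qx_j)+C\alpha$, with $C$ independent of $L$
when $\alpha$ is small. On $\mathcal N$, the term $L\alpha W_1$ absorbs this
error. Outside $\mathcal N$, the function $W$ is bounded below. So, with
$\delta=C\sqrt\alpha$ for a large enough $C$,
\begin{equation}\label{e.metric}
W_\alpha(x_{j+1})\le\lambda_1^{-2}\,4\max\{x_j^2,\delta^2\}\,W_\alpha(x_j).
\end{equation}
Since $c'\alpha\le W_\alpha\le C$, this gives
\begin{equation}\label{e.loss}
\sum_{j=1}^n\log|2x_j|\ge n\log\lambda_1-C(\alpha)-\sum_{j=1}^n\log^+\frac\delta{|x_j|}.
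\end{equation}
Let $B=(-\delta,\delta)$. If $x_n\in B$ and $x_i,\dots,x_{n-1}\notin B$, then
\eqref{e.metric} yields
\begin{equation}\label{e.return}
\prod_{j=i}^{n-1}|2x_j|\ge c'\lambda_1^{n-i};\qquad
\prod_{j=i}^{n-1}|2x_j|\ge c'\alpha^{-1/2}\quad\text{if also }x_{i-1}\in B.
\end{equation}
In particular, visits to $B$ are at least $c'\log(1/\alpha)$ apart.

\smallskip
\noindent{\em Step 2: deep returns are rare.}
Take $l$ of order $\log(1/\alpha)$ with $\lambda_1^l\ge\alpha^{-1/2}$. Let
$n>l$ and $0<\eta\le\delta$. If $|x_n|<\eta$, then by \eqref{e.return} there is
$i\in[n-l,n-1]$ such that $x_i,\dots,x_{n-1}\notin B$ and the product in
\eqref{e.return} is at least $c'\alpha^{-1/2}$.

Fix $i$ and all the parameters except $t=t_{i-1}$. Write $x_n=X(t)$, and let
$Y$ be the set of values $t\in[a_0-\alpha,a_0+\alpha]$ for which these
properties hold. Let $t\in Y$. The product above is $|X'(t)|$, and
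\eqref{e.return} gives $|\partial x_j/\partial t|\le C|X'(t)|$ for
$i\le j\le n$. Consider the interval about $t$ of radius
$$
\rho(t)=\frac{c''\delta}{l\,|X'(t)|}\le C\alpha,
$$
with $c''$ small. By induction on $j<n$, on this interval $x_j$ varies by at
most $|x_j|/(4l)$, and $\partial x_{j+1}/\partial t$ varies by a factor at most
$2$. So $Y$ meets the interval in length at most
$4\eta/|X'(t)|=Cl(\eta/\delta)\rho(t)$. Extracting a cover of $Y$ with overlap
at most $2$, we get $|Y|\le Cl\alpha\eta/\delta$. By \eqref{e.arcsine}, summing
over $i$,
$$
\PP(|x_n|<\eta)\le Cl^{3/2}\sqrt{\eta/\delta}.
$$
Separating the values below and above $4\log l$ gives
$$
\EE\log^+\frac\delta{|x_n|}\le4\log l\cdot\PP(x_n\in B)+Cl^{-1/2}.
$$
For $1\le n\le l$ the left side is at most $C(\alpha)$, by \eqref{e.arcsine}.
Visits to $B$ have frequency $O(1/l)$. So the last sum in \eqref{e.loss} has
expectation at most $C(\alpha)+Cnl^{-1/2}$. The lemma follows with
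$c_3=\frac12\log\lambda_1$.
\end{proof}

\begin{Lemma}\label{l.two}
For small $\alpha$ and $0<|b|<b_0(\alpha)$, the maps
$H_{\theta_j}(x,y)=(t_j-x^2+by,-bx)$ of $\Sigma=I\times[-1,1]$ satisfy
\eqref{e.average}.
\end{Lemma}

\begin{proof}
Let $(x_j,y_j)$ be the orbit of $z$, and $e_j$ the first coordinate of
$DH^j(z)v$. Then
$$
e_{j+1}=-2x_je_j-b^2e_{j-1}\qquad(j\ge1),
$$
and $e_j$ depends only on $t_0,\dots,t_{j-2}$. The pair $(e_0,e_1)$ is bounded
away from zero, for fixed $b$. So $e_2$ belongs to a compact set of non-zero
affine functions of $t_0$, and $\EE\log|e_2|\ge-C(\alpha,b)$.

For $j\ge2$ put $r_j=e_{j+1}/e_j=-2x_j-b^2e_{j-1}/e_j$. Given
$t_0,\dots,t_{j-2}$, this is $-2t_{j-1}$ plus a constant. By \eqref{e.arcsine},
the conditional probability of $|r_j|<\eta$ is at most $C\sqrt{\eta/\alpha}$.
In particular $r_j$ is well defined almost surely, and the negative parts of
$\log|r_j|$ are uniformly integrable, independently of $b$ and of the past.

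Fix a block length $n$, and condition on $t_0,\dots,t_{i-1}$, where $i\ge1$.
Let $\tilde x_j$ be the orbit with $b=0$, the same parameters, and
$\tilde x_i=x_i$. For $i+2\le j\le i+n$, we have $x_j-\tilde x_j\to0$ and
$b^2/r_{j-1}\to0$ in probability as $b\to0$, uniformly in the conditioning. By
uniform integrability and Lemma~\ref{l.one}, for small $b$,
$$
\EE\Big[\sum_{j=i+1}^{i+n}\log|r_j|\ \Big|\ t_0,\dots,t_{i-1}\Big]\ge c_3n-C'(\alpha).
$$
Choose $n$ so that the right side is at least $1$, and then choose $b_0$.
Adding $k$ blocks gives $\EE\log|e_{kn+2}|\ge k-C(\alpha,b)$, which is positive
for large $k$.
\end{proof}

\begin{Remark}\rm
Dissipation in the fibres is not needed. Take the standard maps
$H_\theta(x,y)=(2x-y+L\sin2\pi x+\theta,\,x)$ of the torus. Given the past, the
ratio $r_j$ above is $2\pi L\cos2\pi x_j$ plus a constant, with $x_j$ uniform.
Jensen's formula gives $\EE\log|r_j|\ge\log(\pi L)$. So \eqref{e.average} holds
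whenever $\pi L>1$, and Theorems \ref{t.A} and \ref{t.B} apply near the
corresponding skew products.
\end{Remark}

\section{Uniqueness and mixing}\label{s.mixing}

By Section~\ref{s.average} and Theorem~\ref{t.B}, a $C^2$ neighbourhood of
$f_{\alpha,b,d}$ satisfies (U1) and (U2) with $q=2$. By item 4 of
Theorem~\ref{t.A}, it remains to prove that $f_{\alpha,b,d}$ itself has a
unique SRB measure, and that it is mixing.

\begin{Lemma}\label{l.criterion}
In the setting of Theorem~\ref{t.A}, suppose that $f$ has a hyperbolic fixed
point $z_*\in U$ of unstable dimension $q$. Suppose that every $C^{1,1}$ disc
tangent to $\cK$ has an iterate meeting $W^s(z_*)$ transversally at an
interior point. Then $f$ has a unique SRB measure, and it is mixing.
\end{Lemma}

\begin{proof}
By \eqref{e.pure}, for each $i$ there is an open disc tangent to $\cK$ in which
almost every point belongs to $B_i$. By the inclination lemma, its iterates
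under $G$ contain discs converging in the $C^1$ topology to a local unstable
manifold of $z_*$. The curvature inequality in the proof of
Lemma~\ref{l.times}, applied to an iterate near $z_*$, shows that their
curvature is eventually bounded by a constant depending only on $f$ and $z_*$.

We were free to take $r$ as small as we wished. So we may assume that these
discs contain standard discs converging to the standard disc
$D_*\subset W^u(z_*)$ centred at $z_*$. Since $w_i=1$ on them, continuity gives
$w_i(D_*)=1$. This holds for every $i$, so there is only one $\nu_i$. It is
$f$-invariant and mixing.
\end{proof}

Let $x^*=(\sqrt{1+4a_0}-1)/2$ be the positive fixed point of $Q$, and note that
$2x^*>1.2$. For small $b$, the map $H_0$ has a saddle near $(x^*,0)$. Its local
stable manifold $S$ is a graph over $y\in[-1,1]$, which is $C^1$ close to the
line $x=x^*$. The saddle gives a fixed point $z_*$ of $f_{\alpha,b,d}$ over
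$\theta=0$, of unstable dimension $2$, with
$W^s(z_*)\supset\{0\}\times\mathbb D\times S$.

\begin{Proposition}\label{p.cross}
If $b$ is small and $d$ is large, the fixed point $z_*$ satisfies the
hypothesis of Lemma~\ref{l.criterion}.
\end{Proposition}

\begin{proof}
Let $D$ be a disc tangent to $\cK$. After replacing it by an iterate, we may
assume that it contains a flat graph. Through each point of this graph there
passes a $C^1$ curve contained in $D$ and in a fibre
$\{\theta=\mathrm{const}\}$. We project these curves to $\Sigma$, where they
have a uniform, possibly tiny, size and are tangent to $v$.

We choose the digits of $\theta$ in base $d$ one at a time. Each choice selects
one of the $d$ flat graphs in the image. It fixes the parameter $t_j$ within
$O(1/d)$ of any prescribed value in $[a_0-\alpha,a_0+\alpha]$. Along a flat
graph, $(z,\pm v)$ is constant up to $O(1/d)$. So the estimates below hold
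simultaneously for all $\theta$ having the chosen digits. Fix
$0<\eta\le\alpha/8$ such that $2x\ge1.2$ when $|x-x^*|\le\eta$.

\smallskip
\noindent{\em Step 1: making the direction horizontal.}
Let $(e,e')$ be the direction after one iterate; it does not depend on $t_0$.
The next direction is $(-2x_1e+be',-be)$. For one of the two choices
$t_0=a_0\pm\alpha$, its first coordinate has modulus at least $2\alpha|e|$. So
we can make its slope at most $1/2$.

\smallskip
\noindent{\em Step 2: approaching the saddle.}
Consider first $b=0$. Given $x_1$, the possible values of $x_2$ fill an
interval. Every point of $I$ eventually enters $[Q^2(0),Q(0)]$, where $Q$ is
mixing. So there are parameters $t_1,\dots,t_{n-1}$ for which
$|x_n-x^*|<\eta/8$. After a small change of these parameters, $x_j\neq0$ for
$2\le j\le n$. By compactness of $I$, we may take $n$ bounded and
$|x_j|\ge\eta_1$, with $\eta_1=\eta_1(\alpha)>0$.

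For small $b$ and large $d$, the same choices give $|x_j|\ge\eta_1/2$ and
$|x_n-x^*|\le\eta/4$. Where $|x|\ge\eta_1/2$, slopes at most $1$ are mapped to
slopes at most $1/2$. So at time $n$ each fibre curve contains, around its
marked point, a graph of slope at most $1$ and of some uniform length.

\smallskip
\noindent{\em Step 3: waiting near the saddle.}
This is a blender argument, in the sense of \cite{BD}. If
$|x_j-x^*|\le\eta/4$, we prescribe $t_j=x^*+x_j^2$, which is within $\alpha$ of
$a_0$. Then $|x_{j+1}-x^*|\le|b|+O(1/d)\le\eta/4$. So the marked point can be
kept in this strip for as long as we please.

In the strip $|x-x^*|\le\eta$, graphs of slope at most $1$ are mapped to such
graphs, and their horizontal length is multiplied by at least $1.1$. So after
finitely many steps every fibre curve contains a graph extending a horizontal
distance $\eta/2$ on each side of the marked point. This graph crosses $S$
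transversally. We take all the remaining digits to be zero, so that the curve
lies over $\theta=0$. The corresponding iterate of $D$ is transverse to the
fibres, and therefore meets $W^s(z_*)$ transversally.
\end{proof}

Lemma~\ref{l.criterion}, Proposition~\ref{p.cross} and Theorem~\ref{t.A}
complete the proof of Theorem~\ref{t.C}.

\end{document}
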